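\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\one}{\mathbf 1}
\newcommand{\vtx}{\operatorname{vert}}
\newcommand{\ord}{\operatorname{ord}_2}

\begin{document}

\title{The minimum size of a product of two spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a triangulation of $S^i\times S^j$ with $i+j+r+4$ vertices forces a map $S^i\times S^j\to S^r$ that is odd in each variable. Hence the minimal number of vertices is exactly $2(i+j)+4$ whenever $\binom{i+j}{i}$ is odd. We also raise the Brehm--K\"uhnel bound $3d/2+3$ to the asymptotically optimal $2d-O(\log d)$ for every closed $d$-manifold with torsion-free homology that is not a homology sphere.
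\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\vtx(M)$ be the least number of vertices of a simplicial complex homeomorphic to the manifold $M$. This number is known for few manifolds; see Lutz's survey~\cite{Lutz}. Lee, Lim and Nevo~\cite{LLN} recently proved $\vtx(T^3)=15$ by playing complementary induced subcomplexes against each other. For real projective spaces there are now superpolynomial lower bounds~\cite{Frick}. We study the manifolds that need the fewest vertices.

The basic result here is due to Brehm and K\"uhnel~\cite{BK}: a combinatorial $d$-manifold with fewer than $3d/2+3$ vertices is a sphere. They also showed that equality can hold for a non-sphere only if $d\in\{2,4,8,16\}$. On the other hand, K\"uhnel~\cite{Kuhnel} triangulated a sphere bundle over the circle with $2d+3$ vertices in every dimension. The same gap between $3d/2$ and $2d$ occurs for products of two spheres. For $1\le i\le j$,
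\begin{equation}\label{eq:known}
i+2j+4\le \vtx(S^i\times S^j)\le 2i+2j+4 .
\end{equation}
The lower bound is from~\cite{BK}; see~\cite{GMP} for homotopy-invariant bounds. The upper bound is a construction of Klee and Novik~\cite{KN}. The only exact values we know of in the literature are those for $S^1\times S^j$~\cite{BD,CSS}, and the values $11$, $12$, $13$ for $S^2\times S^2$, $S^2\times S^3$, $S^3\times S^3$~\cite{KL,Lutz}.

We prove that the upper bound in~\eqref{eq:known} is always close to the truth and is often exact. The reason is a connection with axial maps of projective spaces. Call a continuous map $\mu$ on $S^i\times S^j$ \emph{bi-odd} if $\mu(-\xi,u)=-\mu(\xi,u)=\mu(\xi,-u)$.

\begin{theoremA}\label{thm:A}
Let $1\le i\le j$. If $S^i\times S^j$ has a triangulation with $i+j+r+4$ vertices, then there is a bi-odd map $S^i\times S^j\to S^r$.
\end{theoremA}

The \emph{Hopf--Stiefel number} $a\circ b$ is the least $R$ such that $(x+y)^R\in(x^a,y^b)$ in $\F_2[x,y]$.

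\begin{corollary}\label{cor:products}
Let $1\le i\le j$.
\begin{enumerate}
\item[(a)] $\vtx(S^i\times S^j)\ge i+j+3+(i+1)\circ(j+1)$. In particular,
\[
\vtx(S^i\times S^j)=2i+2j+4\qquad\text{whenever }\tbinom{i+j}{i}\text{ is odd.}
\]
\item[(b)] The lower bound in~\eqref{eq:known} can be attained only if $S^j$ carries $i$ pointwise independent vector fields.
\item[(c)] If $k\ne1,3,7$, then $\vtx(S^k\times S^k)\ge 2k+4+\operatorname{imm}(\RP^k)$, where $\operatorname{imm}$ denotes the least dimension of a Euclidean space into which the manifold immerses.
\end{enumerate}
\end{corollary}

The bound in (a) is an equality in all the previously known cases listed above. It also determines $\vtx$ for every product of two spheres of total dimension $2^m-1$.

The method needs only one non-zero cup product, so it applies to arbitrary simplicial complexes.

\begin{theoremA}\label{thm:B}
Let $K$ be a simplicial complex on $n$ vertices. Suppose that $\alpha\beta\ne0$ for some $\beta\in H^i(K;\F_2)$ and $\alpha\in H^j(K;\F_2)$ with $i,j\ge1$, and put $d=i+j$. Then
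\[
n\ge d+1+i\circ j\ge d+1+2^{\lfloor\log_2(d-1)\rfloor}.
\]
\end{theoremA}

\begin{theoremA}\label{thm:C}
If in addition $H_*(K;\Z)$ has no $2$-torsion, then $n>2d-32\log_2 d$.
\end{theoremA}

By Poincar\'e duality, Theorem~\ref{thm:B} applies to every complex homotopy equivalent to a closed connected $d$-manifold that is not a mod $2$ homology sphere. When $d-1$ is a power of $2$ it gives $n\ge 2d$, which is within three of K\"uhnel's example. Theorem~\ref{thm:C} and the upper bound in~\eqref{eq:known} give the following in all dimensions.

\begin{corollary}
The least number of vertices of a triangulated closed connected $d$-manifold that has torsion-free homology and is not a homology sphere is $2d-O(\log d)$. Moreover, $\vtx(S^i\times S^j)=2(i+j)-O(\log(i+j))$ uniformly in $i,j\ge1$.
\end{corollary}

\textbf{Proof sketch.}
Realize $K$ in $\R^n$. If $p\ne q$ are points of $K$, the positive and negative parts of $p-q$ are supported on disjoint faces, one containing a point homotopic to $p$ and the other a point homotopic to $q$. Up to homotopy, then, the direction of $p-q$ remembers both points. Hence cycles in the space of pairs of distinct points behave as if they were embedded in $\RP^{n-2}$. A cup product provides such a cycle of large dimension. On the part of the cycle that matters, its normal bundle is stably a multiple of the tautological line bundle. If $n$ is small, this bundle would need a smaller geometric dimension than it has. We detect this by normal bordism for Theorem~\ref{thm:A}, by Steenrod squares for Theorem~\ref{thm:B}, and by complex cobordism for Theorem~\ref{thm:C}.

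Several ingredients are borrowed. Deleted products and joins go back to van Kampen; see~\cite{Matousek}. Obstructing embeddings by Steenrod squares is Thom's idea. For smooth embeddings without parallel tangents, a link with bilinear maps was found by Ghomi and Tabachnikov~\cite{GT}; see also Frick and Harrison~\cite{FH}. Cobordism Euler classes were used against axial maps by Astey~\cite{Astey} and Davis~\cite{Davis}, and Lemma~\ref{lem:algebra} is a crude version of their estimates.

\subsection*{Organization of the paper}
Section~2 contains the lemma on differences, the construction of the cycle, and a binomial estimate. Section~3 proves Theorem~\ref{thm:A} and Corollary~\ref{cor:products}. Section~4 proves Theorems~\ref{thm:B} and~\ref{thm:C}. Section~5 conjectures a converse to Theorem~\ref{thm:A}.

\section{Differences of points and a binomial estimate}

Throughout, $K$ is a simplicial complex on a set $V$ of $n$ vertices, and $K$ is not a simplex. We realize $|K|$ in $\R^V$ and write
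\[
C=\{p\in\R^V_{\ge0}:\operatorname{supp}p\in K\}
\]
for the cone over it. For $f\in\R^V$, let $f=f_+-f_-$ be the decomposition into positive and negative parts. Let $\one$ be the all-ones vector, $E=\one^\perp$, and $S(E)\cong S^{n-2}$ the unit sphere of $E$ with the antipodal involution. The real line bundle associated with a free involution is denoted by $L$, and $H=L\otimes\C$.

\subsection{The direction of a difference}

We show that a pair of points can be recovered, up to homotopy, from the direction of its difference.

Let $J=(C\times C)\setminus\{(0,0)\}$ and $J^\circ=\{(p,q)\in J:p\ne q\}$, with the involution that swaps the factors. The set $C-C$ consists of the vectors $f$ with $f_+,f_-\in C$, and it contains no non-zero multiple of $\one$. So we can define an equivariant map $\iota:J^\circ\to S(E)$ by projecting $p-q$ orthogonally to $E$ and normalizing. Put
\[
Y=\iota(J^\circ),\qquad Y_0=\iota(|K|^2\setminus\Delta),
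\]
where $\Delta$ is the diagonal.

\begin{lemma}\label{lem:diff}
\begin{enumerate}
\item[(a)] There is an equivariant map $\Pi:Y\to J$ such that $\Pi\iota$ is equivariantly homotopic to the inclusion $J^\circ\to J$.
\item[(b)] The set $Y_0$ is compact. There is an equivariant map $\Pi_0:Y_0\to|K|^2$ such that $\Pi_0\iota$ is equivariantly homotopic to the inclusion $|K|^2\setminus\Delta\to|K|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(p,q)\in J^\circ$ and $f=p-q$, the segment from $(p,q)$ to $(f_+,f_-)$ lies in $J^\circ$, because $0\le f_+\le p$ and $0\le f_-\le q$.

(b) We have $Y_0=S(E)\cap(C-C)$, which is compact. Put $\Pi_0(f)=(f_+,f_-)/\|f_+\|_1$. The segment above, rescaled into $|K|^2$, is the required homotopy.

(a) For $f\in\R^V$ define
\[
c_-(f)=\max_{A\notin K}\,\min_{v\in A}f(v),\qquad c_+(f)=\min_{A\notin K}\,\max_{v\in A}f(v).
\]
Then $f-c\one\in C-C$ if and only if $c_-(f)\le c\le c_+(f)$. The midpoint $c(f)=(c_-(f)+c_+(f))/2$ is continuous, odd and positively homogeneous, and $c(f+t\one)=c(f)+t$. For $g\in Y$ put
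\[
\Pi(g)=\bigl((g-c(g)\one)_+,\ (g-c(g)\one)_-\bigr)\in J .
\]
If $f=p-q$, then both $0$ and $c(f)$ lie in $[c_-(f),c_+(f)]$. So $f-tc(f)\one$ is a non-zero element of $C-C$ for $0\le t\le1$. The homotopy first follows the segment to $(f_+,f_-)$, then takes the positive and negative parts of this path, and finally rescales.
\end{proof}

\subsection{A substitute for the tangent bundle}

We construct a cycle in $Y_0/\pm$ that has the same characteristic numbers as a projectivized tangent bundle.

Extend $\Pi_0$ equivariantly to a neighborhood of $Y_0$ in $S(E)$. Inside the image of this neighborhood in $\RP^{n-2}$, choose a compact smooth codimension-zero submanifold $U$ whose interior contains $Y_0/\pm$. Let $X=\partial(U\times[0,1])$ be its double, with the projection $\kappa:X\to\RP^{n-2}$. Then $X$ is a closed $(n-2)$-manifold containing a copy of $Y_0/\pm$, and
\[
TX\oplus\R\cong(n-1)L .
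\]
The extension of $\Pi_0$ induces a map
\[
\psi:X\to D_2K:=S^\infty\times_{\Z/2}|K|^2 .
\]
Let $\delta:|K|\times\RP^\infty\to D_2K$ be induced by the diagonal.

\begin{lemma}\label{lem:cycle}
Let $h:Q\to|K|$ be a map from a closed smooth $d$-manifold, and let $\beta$ be an unoriented cobordism class of $K$ of degree $i$. Let $B\to Q$ represent $h^*\beta\cap[Q]$, and let $N_0\to B$ be the projectivization of the pullback of $TQ$. There are a closed manifold $N$ and maps $f:N\to X$ and $\rho:N\to|K|$ such that:
\begin{enumerate}
\item[(i)] $\psi f$ is homotopic to $\delta\circ(\rho,\kappa f)$;
\item[(ii)] $(\rho,\kappa f):N\to|K|\times\RP^\infty$ is bordant to the map on $N_0$ given by $h$ and the tautological line bundle.
\end{enumerate}
If $Q$ is stably complex and $\beta\in MU^i(K)$, the same holds in complex bordism, provided that for odd $d$ we replace $N_0$ by the zero set of a generic section of $L$. In this case a generic fiber of $N_0\to B$ can be taken to be $\RP^{2d'-1}$, where $d'=\lfloor d/2\rfloor$, and the stable complex tangent bundle of $N_0$ restricts on it to $d'H$.
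\end{lemma}

\begin{proof}
Choose an invariant neighborhood $O$ of $\Delta$ in $|K|^2$ with an equivariant deformation retraction $\rho:O\to\Delta=|K|$. Let $W\subset Q\times Q$ be a compact invariant smooth codimension-zero submanifold that lies in $(h\times h)^{-1}(O)$ and contains $(h\times h)^{-1}(\Delta)$ in its interior. A regular sublevel set of a suitable invariant function will do. Put $S=\partial W/(\Z/2)$.

Since $h\times h$ maps $\partial W$ into $O\setminus\Delta$, the maps $\iota$ and $\rho$ induce maps $S\to Y_0/\pm\subset X$ and $S\to|K|$. They satisfy (i) by Lemma~\ref{lem:diff}(b) and the choice of $O$. Remove from $W$ a thin open tubular neighborhood of the diagonal of $Q$, and divide by the involution. The result $W'$ is a bordism over $|K|\times\RP^\infty$ from $S$ to the projectivization of $TQ$. Let $N\to S$ represent $\rho^*\beta\cap[S]$. Capping the bordism $W'$ with $\beta$ gives (ii).

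Now suppose that $\xi=TQ\oplus\R^k$ is a complex bundle, so that $k\equiv d\pmod 2$. The bundle $\xi\times\xi$ descends to a complex bundle on $W'$, whose underlying real bundle is $TW'\oplus\R^k\oplus kL$. Note that $2L$ underlies $H$. If $d$ is even, subtracting $\frac k2H$ gives a stable complex structure on $W'$. If $d$ is odd, first replace $W'$ by the zero set of a generic section of $L$, and then subtract $\frac{k+1}2H$. Over a point of the diagonal of $Q$, the bundle $\xi\times\xi$ is $\frac{d+k}2(\C\oplus H)$. In both cases the difference is stably $d'H$.
\end{proof}

\subsection{A Hopf--Stiefel estimate in mixed characteristic}

The number $a\circ b$ can be as small as $(a+b)/2$. We show that for a formal group law of height two the corresponding loss is only logarithmic. The ring we use is Drinfeld's ring of level structures~\cite{Drinfeld}, which we construct by hand.

Let $F$ be the formal group law over $\Z[t]$ of the Weierstrass curve with $a_1=t$, $a_3=1$ and $a_2=a_4=a_6=0$. Its $2$-series is $[2](T)=Tg(T)$, where $g(T)=2-tT-7T^3+O(T^4)$; see~\cite[Chapter~IV]{Silverman}. With $\Z_2$ the $2$-adic integers, put
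\[
D=\Z_2[[t,x,y]]\Big/\Bigl(g(x),\ \frac{g(x)-g(y)}{x-y}\Bigr),\qquad z=F(x,y)\in D .
\]
In $D$ we have $[2](x)=[2](y)=0$.

\begin{lemma}\label{lem:algebra}
The ring $D$ is a two-dimensional regular local ring with regular parameters $x,y$. If $a,b\ge1$ and $z^l\in(x^a,y^b)$, then
\[
l>a+b-16\log_2(a+b).
\]
\end{lemma}

\begin{proof}
Modulo the square of the maximal ideal of $\Z_2[[t,x,y]]$, the two relations are $2$ and $-t$. This proves the first claim. So the graded ring of $D$ with respect to its maximal ideal $\mathfrak m$ is $\F_2[x,y]$. The relations give
\[
t\equiv-7(x^2+xy+y^2)\pmod{\mathfrak m^3},\qquad 2\equiv tx+7x^3\equiv-7xy(x+y)\pmod{\mathfrak m^4}.
\]
Hence the initial form of $2$ is $xy(x+y)$. Since $z-x-y$ is divisible by $xy$, we may multiply $x$ by a unit and assume $z=x+y$.

Let $P$ be the power of $2$ with $2\log_2(a+b)<P\le4\log_2(a+b)$. It suffices to prove $l>a+b-4P$. Reducing modulo $x$ and modulo $y$ shows $l\ge\max(a,b)$, so we may assume $a,b\ge P$. Choose multiples $k,k'\ge0$ of $P$ with
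\[
a-P<k+P\le a,\qquad b-P<k'+P\le b .
\]
Put $l'=k+k'$ and $I=(x^{k+P},y^{k'+P})\supseteq(x^a,y^b)$. We show that $z^{l'}\notin I$. This gives $l>l'>a+b-4P$.

Modulo $I$,
\[
z^{l'}\equiv\sum_{|c|<P}\binom{l'}{k+c}x^{k+c}y^{k'-c}.
\]
Let $e=\ord\binom{l'}k$. By Kummer's theorem, $e\le\log_2(a+b)<P/2$. For $0<c<P$ with $c\le k'$, the ratio
\[
\binom{l'}{k+c}\Big/\binom{l'}{k}=\frac{k'(k'-1)\cdots(k'-c+1)}{(k+1)\cdots(k+c)}
\]
has $2$-adic order $\ord k'-\ord c>0$. The same holds for negative $c$, by symmetry. So the term with $c=0$ is the only one of lowest $\mathfrak m$-adic order, and the sum has initial form $\bigl(xy(x+y)\bigr)^ex^ky^{k'}$. Since $2e<P$, this form does not lie in the ideal $(x^{k+P},y^{k'+P})$ of $\F_2[x,y]$. That ideal is the initial ideal of $I$, because its generators form a regular sequence. Hence $z^{l'}\notin I$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

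We use the following result of Koschorke~\cite[Theorem~3.7]{Koschorke}. Let $\eta$ be a real vector bundle of rank $r+1$ over a closed smooth manifold $P$. The zero set of a transverse section defines a class
\[
\omega(\eta)\in\Omega_{\dim P-r-1}(P;\eta-TP).
\]
Here $\Omega_*(P;\varphi)$ is the bordism group of closed manifolds over $P$ whose stable normal bundle is identified with the pullback of $\varphi$. If $\dim P<2r$ and $\omega(\eta)=0$, then $\eta$ has a nowhere zero section.

We take $P=\RP^i\times\RP^j$ and $\eta=(r+1)\,L\otimes L'$, where $L$ and $L'$ are the tautological bundles of the two factors. Sections of $\eta$ are bi-odd maps $S^i\times S^j\to\R^{r+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Identify $|K|$ with $S^i\times S^j$, and let $n=i+j+r+4$.

\emph{Step 1: $r\ge j$.} This is the lower bound in~\eqref{eq:known}, and we recall its proof. The subcomplex induced on the vertices outside a facet is a deformation retract of the complement of that facet. By duality it has the homology of $S^i\vee S^j$. A complex on at most $j+2$ vertices with $H_j\neq0$ is the boundary of a simplex. Hence $n-(i+j+1)\ge j+3$.

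\emph{Step 2: two equivariant maps.} Write the points of $S^{2j+1}$ as $(u,v)$ with $u,v\in\R^{j+1}$, and give this sphere the involution $(u,v)\mapsto(u,-v)$. Let
\[
\Sigma=S^i\times S^{2j+1},\qquad \tau(\xi,u,v)=(-\xi,u,-v),
\]
and let $\pi_0:\Sigma\to S^{2j+1}$ be the projection. Extend the identification $S^i\times S^j=|K|$ to a map $\Phi:S^i\times\R^{j+1}\to C$ that is positively homogeneous in the second variable. Likewise, extend the projection $|K|\to S^j$ to a positively homogeneous map $\lambda:C\to\R^{j+1}$. Define equivariant maps
\begin{align*}
\gamma&:\Sigma\to J^\circ, & \gamma(\xi,u,v)&=\bigl(\Phi(\xi,u+v),\ \Phi(-\xi,u-v)\bigr),\\
\theta&:J\to S^{2j+1}, & \theta(p,q)&=\text{the normalization of }\bigl(\lambda(p)+\lambda(q),\ \lambda(p)-\lambda(q)\bigr).
\end{align*}
Then $\theta\gamma=\pi_0$. Put $\iota_1=\iota\gamma:\Sigma\to S(E)$ and $\pi_1=\theta\Pi\iota_1:\Sigma\to S^{2j+1}$. By Lemma~\ref{lem:diff}(a), $\pi_1$ is equivariantly homotopic to $\pi_0$. By construction,
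\begin{equation}\label{eq:factor}
\iota_1(s)=\iota_1(s')\quad\Longrightarrow\quad\pi_1(s)=\pi_1(s').
\end{equation}

\emph{Step 3: a coincidence class.} Let $G=(\Z/2)^2$ act on $\Sigma\times\Sigma$ and on $\mathcal T=S(E)^2\times(S^{2j+1})^2$. One generator applies the given involutions to all factors, and the other swaps the two factors of each square. The closed submanifold
\[
\mathcal A=\{(e,e,w,-w):e\in S(E),\ w\in S^{2j+1}\}\subset\mathcal T
\]
is invariant, and $G$ acts freely on it. So $G$-maps $\Sigma\times\Sigma\to\mathcal T$, and $G$-homotopies between them, can be made transverse to $\mathcal A$.

Each of $\Sigma\times\Sigma$, $\mathcal T$ and $\mathcal A$ is a product of spheres on which $G$ acts linearly, possibly permuting the factors. Their tangent bundles are therefore stably differences of representations of $G$. The stable normal bundle of a transverse preimage of $\mathcal A$ is the restriction of $T\mathcal T-T\mathcal A-T(\Sigma\times\Sigma)$, so it is induced from a fixed virtual bundle $\varphi$ over $BG$. Thus the preimage of $\mathcal A$, divided by $G$, defines a class in $\Omega_*(BG;\varphi)$ that depends only on the $G$-homotopy class of the map. For
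\[
\Psi_1(s,s')=\bigl(\iota_1(s),\iota_1(s'),\pi_1(s),\pi_1(s')\bigr)
\]
the preimage is empty by~\eqref{eq:factor}, so the class is zero.

\emph{Step 4: computing the class.} Since $\dim E=n-1$, we can write $E=\R^{i+1}\oplus\R^{j+1}\oplus\R^{r+1}$. Choose a transverse section $\mu$ of $\eta$, and extend it to a smooth map $S^i\times\R^{j+1}\to\R^{r+1}$ that is odd in each variable. Let $\iota_0(\xi,u,v)$ be the normalization of $(\xi,v,\mu(\xi,u))$. This is an equivariant map $\Sigma\to S(E)$. By Step~1 we have $\dim\Sigma=i+2j+1<n-2$, and $\tau$ is free, so $\iota_0$ is equivariantly homotopic to $\iota_1$. Hence $\Psi_1$ is $G$-homotopic to the map $\Psi_0$ built in the same way from $\iota_0$ and $\pi_0$.

The preimage $\Psi_0^{-1}(\mathcal A)$ is cut out transversally by the equations
\[
(u',v')=(-u,-v),\qquad \xi'=\xi,\qquad v=0,\qquad \mu(\xi,u)=0 .
\]
The first three equations cut out a copy of $S^i\times S^j$, on which the two generators of $G$ act by the antipodal maps of the two factors. Its quotient is $P$. These equations identify $\varphi|_P$ with $\eta-TP$, and the last one then shows that the class of $\Psi_0$ is the image of $\omega(\eta)$ under
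\[
\Omega_{i+j-r-1}(P;\varphi)\longrightarrow\Omega_{i+j-r-1}(BG;\varphi).
\]
The map $P\to BG=\RP^\infty\times\RP^\infty$ is $i$-connected, and $i+j-r-1<i$. So this homomorphism is injective, and $\omega(\eta)=0$.

\emph{Step 5: conclusion.} If $i+j<2r$, Koschorke's theorem gives the required map. Otherwise $i=j=r$. The vanishing of $\omega(\eta)$ implies that the mod $2$ Euler class $(x+y)^{r+1}$ of $\eta$ vanishes in $\F_2[x,y]/(x^{r+1},y^{r+1})$. So $r+1$ is a power of $2$, and $\RP^r$ is orientable. Subdivide one facet of $K$ and apply the case already proved. This gives a bi-odd map $S^r\times S^r\to S^{r+1}$.

By Adem, Gitler and James~\cite{AGJ}, a bi-odd map $S^k\times S^k\to S^m$ with $m>k$ exists if and only if $\RP^k$ immerses in $\R^m$. Thus $\RP^r$ is stably parallelizable, which forces $r\in\{1,3,7\}$ by~\cite{Adams}. For these $r$, multiplication of complex numbers, quaternions or octonions is a bi-odd map $S^r\times S^r\to S^r$.
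\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products}]
(a) A nowhere zero section of $\eta$ gives $(x+y)^{r+1}\in(x^{i+1},y^{j+1})$ in $\F_2[x,y]$. If $\binom{i+j}i$ is odd, this forces $r\ge i+j$, and the construction of~\cite{KN} gives equality.

(b) A bi-odd map $S^i\times S^j\to S^j$ is a fiberwise map of odd degree from the trivial $S^j$-bundle over $\RP^i$ to the sphere bundle of $(j+1)L$. By~\cite{AdamsJ}, $(j+1)(L-1)$ then vanishes in the $2$-group $J(\RP^i)\cong\widetilde{KO}(\RP^i)$. This is the Radon--Hurwitz condition for $S^j$ to carry $i$ independent vector fields.

(c) The sphere $S^k$ is not parallelizable, so $r>k$ by (b). Now apply~\cite{AGJ}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}

Both proofs evaluate an instability relation on the cycle of Lemma~\ref{lem:cycle}. We begin with Steenrod squares.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
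By Thom's theorems~\cite{Thom}, there is a closed $d$-manifold $h:Q\to|K|$ on which $\alpha\beta$ evaluates to $1$, and $\beta$ lifts to unoriented cobordism. Apply Lemma~\ref{lem:cycle}. Then $\dim B=j$, the class $\alpha$ evaluates to $1$ on $B$, and $\dim N=d+j-1$. Put $R=n-1-d\ge0$. The virtual normal bundle $\nu=(n-1)L-\R-TN$ of $f:N\to X$ has rank $R-j$. Since $Sq^k(f_*1)=f_*w_k(\nu)$, and $Sq^k$ vanishes on classes of degree less than $k$,
\begin{equation}\label{eq:unstable}
f_*w_k(\nu)=0\qquad\text{for }k>R-j .
\end{equation}

Let $x=w_1(L)$, and let $\phi\in H^{2j}(X;\F_2)$ be the pullback under $\psi$ of the external Steenrod square of $\alpha$. By Lemma~\ref{lem:cycle}(i),
\[
f^*\phi=\sum_m\rho^*(Sq^m\alpha)\,x^{j-m}.
\]
Fix $k\ge0$ with $R-j<k<i$. By~\eqref{eq:unstable}, the number $\langle f^*\phi\cdot x^{i-1-k}w_k(\nu),[N]\rangle$ is zero.

This is a characteristic number of a manifold over $|K|\times\RP^\infty$, so by Lemma~\ref{lem:cycle}(ii) we may compute it on $N_0$. There the sum above reduces to $\alpha x^j$, because $\dim B=j$. The class $\alpha$ is dual to an odd number of fibers $\RP^{d-1}$, and on a fiber $w(\nu)=(1+x)^{n-1}(1+x)^{-d}=(1+x)^R$. So the number is $\binom Rk$ modulo $2$. We have shown that $\binom Rk$ is even whenever $k<i$ and $R-k<j$. That is, $R\ge i\circ j$.

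Finally, let $2^m\le d-1$. All coefficients of $(x+y)^{2^m-1}$ are odd, and $2^m-1\le(i-1)+(j-1)$. Hence $i\circ j\ge2^m$.
\end{proof}

For Theorem~\ref{thm:C} we need three standard facts about complex cobordism. Let $H'$ be the complexified tautological bundle of a projective space $\RP^{2c}$. Write $x=e(H)$ and $y=e(H')$ for the cobordism Euler classes.

\begin{enumerate}
\item[(M1)] A class $\alpha\in MU^{2k}(Z)$ has a natural external square in $MU^{4k}(D_2Z)$. For the generator $\alpha$ of $\widetilde{MU}{}^{2k}(S^{2k})$, this square restricts to $\alpha x^k$ on the diagonal $S^{2k}\times\RP^\infty$. See tom Dieck~\cite{tomDieck}.
\item[(M2)] Let $f:N\to X$ be a map of closed stably complex manifolds of even codimension, with virtual normal bundle $\nu$, and let $m$ be large. Then the class
\[
(f\times1)_*\,e\bigl((\nu\oplus\C^m)\otimes H'\bigr)\in MU^*(X\times\RP^{2c})
\]
is divisible by $y^m$. Indeed, it is $y^m$ times the Steenrod square of $f_*1$; see Quillen~\cite[\S3]{Quillen}. This fact replaces~\eqref{eq:unstable}.
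\item[(M3)] The even-degree part of $MU^*(\RP^{2s-1}\times\RP^{2c})$ is
\[
MU^*[x,y]\big/\bigl([2](x),[2](y),x^s,y^{c+1}\bigr).
\]
This follows from Landweber's K\"unneth sequence~\cite{Landweber}, whose Tor term lies in odd degrees here.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume $i\le j$. Theorem~\ref{thm:B} gives $n\ge d+1+j$, which suffices if $i\le2$. So let $i\ge3$. Add one or two isolated vertices to $K$ so that the number of vertices becomes an odd number $2s+1\ge d+j+2$. The manifold $X$ is then stably complex, with stable tangent bundle $sH$, and $\kappa$ maps it to $\RP^{2s-1}$.

Since $K$ has no $2$-torsion, its Atiyah--Hirzebruch spectral sequences for $MU$ collapse after localizing at $2$. So $\alpha$ and $\beta$ lift to $MU^*(K)$, and there is a closed stably complex $d$-manifold $h:Q\to|K|$ on which $\alpha\beta$ is odd. Apply the complex version of Lemma~\ref{lem:cycle}. It gives $\dim N=j+2d'-1$, where $d'=\lfloor d/2\rfloor$. The bordism from $N$ to $N_0$ has dimension at most $d+j\le2s-1$. So we may take it to be a bordism over $|K|\times\RP^{2s-1}$.

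To adjust parities, let $T$ be a point if $j$ is even and a circle if $j$ is odd. Put
\[
j'=\lceil j/2\rceil,\qquad a=d'-j'\ge1,\qquad b=\lfloor j/2\rfloor\ge1,\qquad l=s-d'.
\]
Let $\alpha_1\in MU^{2j'}(|K|\times T)$ be the product of $\alpha$ with the top class of $T$. Let
\[
f_1=f\times\mathrm{id}\times\mathrm{pt}:\ N\times T\longrightarrow X_1=X\times T\times T .
\]
Its virtual normal bundle $\nu$ has complex rank $l-b$. The map $\psi$ and the diagonal of the first factor $T$ give a map $X_1\to D_2(|K|\times T)$. Let $\phi\in MU^{4j'}(X_1)$ be the pullback of the external square of $\alpha_1$.

Take $m$ large and $c\ge m$. Multiply the class in (M2), formed for $f_1$, by $\phi$, and push it forward along $X_1\to\RP^{2s-1}$. We obtain a class
\[
\Theta\in MU^*(\RP^{2s-1}\times\RP^{2c})
\]
that is divisible by $y^m$. By the projection formula, $\Theta$ is the pushforward from $N\times T\times\RP^{2c}$ of
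\[
f_1^*\phi\cdot e\bigl((\nu\oplus\C^m)\otimes H'\bigr).
\]
By Lemma~\ref{lem:cycle}(i), $f_1^*\phi$ is pulled back from $|K|\times T\times\RP^{2s-1}$, and $\nu$ is stably $sH-TN$. Both factors therefore extend over the bordism, and we may compute $\Theta$ with $N_0$ in place of $N$.

On the $2j'$-manifold $B\times T$, the class $\alpha_1$ has top degree, so it is pulled back from the generator on $S^{2j'}$. By (M1), $f_1^*\phi$ becomes $\alpha_1x^{j'}$. The class $\alpha_1$ is dual to an odd number of fibers $\RP^{2d'-1}$. On each fiber $\nu\cong lH-\C^b$, so the Euler class above is $e(H\otimes H')^l\,y^{m-b}$. Each fiber maps to $\RP^{2s-1}$, up to homotopy, as a linear subspace, which is the zero set of a section of $lH$. Its fundamental class thus pushes forward to $x^l$ times a polynomial in $x$ with constant term $\pm1$. Summing over the fibers,
\[
\Theta=\varepsilon(x)\,x^{l+j'}\,e(H\otimes H')^l\,y^{m-b},
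\]
where $\varepsilon$ has odd constant term.

By (M3) and the universality of the formal group law of $MU$, there is a ring homomorphism from the even-degree part of $MU^*(\RP^{2s-1}\times\RP^{2c})$ to $D/(x^s,y^m)$ that preserves $x$ and $y$. It sends $e(H\otimes H')$ to $z$, the class $\varepsilon(x)$ to a unit, and $\Theta$ to zero. Hence $x^{l+j'}y^{m-b}z^l\in(x^s,y^m)$ in $D$. Since $x,y$ is a regular sequence and $s-l-j'=a$, we get
\[
z^l\in(x^a,y^b).
\]
We have $(d-3)/2\le a+b\le d/2$. Lemma~\ref{lem:algebra} now gives
\[
2s=2l+2d'>(d-3)-32\log_2(d/2)+(d-1)=2d-32\log_2d+28 .
\]
The original complex has at least $2s-1$ vertices, which proves the theorem.
\end{proof}

\section{Toward the remaining products}

Let $r(i,j)$ be the least $r$ for which a bi-odd map $S^i\times S^j\to S^r$ exists. Polynomial multiplication shows that $r(i,j)\le i+j$, in parallel with the Klee--Novik triangulation. We have not constructed any new triangulations, but we expect Theorem~\ref{thm:A} to have a converse.

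\begin{conjecture}
For all $1\le i\le j$, $\vtx(S^i\times S^j)=i+j+4+r(i,j)$.
\end{conjecture}

The conjecture holds when $\binom{i+j}i$ is odd, and in all the other known cases listed in the introduction. It predicts a triangulation of $S^7\times S^7$ with $25$ vertices. By Corollary~\ref{cor:products}(b), this is the only product $S^k\times S^k$ other than $T^2$ and $S^3\times S^3$ that could attain the Brehm--K\"uhnel bound.

We do not know whether the torsion hypothesis in Theorem~\ref{thm:C} can be dropped. Our method also gives nothing for mod $2$ homology spheres.

\end{document}
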